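\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Zint}{\mathbb{Z}}
\newcommand{\Rat}{\mathbb{Q}}
\newcommand{\Rea}{\mathbb{R}}
\newcommand{\Cplx}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem{cor}[prop]{\bf Corollary}

\begin{document}

\title[Torus parametrization of monodromy]
{Local systems of geometric origin and torus parametrization of monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that systems of geometric origin can be Zariski dense in a moduli space of Fuchsian systems only if that space is an open subset of a finite quotient of an algebraic torus. The traces of the monodromy are then Laurent polynomials. In all other cases the systems of geometric origin lie in a subvariety of codimension at least two. The rank and the singularities are arbitrary, and the same alternative holds for every component of the character variety of a smooth projective variety. For rank two with four singularities, the torus occurs exactly for the parameters of Picard's solution of the sixth Painlev\'e equation.
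\end{abstract}

\maketitle

\section{Introduction}

A complex local system is of geometric origin if, on a dense Zariski open set, it is a direct summand of $R^if_*\Cplx$ for a smooth projective morphism $f$. When the solutions of a Fuchsian equation form such a local system, they are periods of algebraic differential forms. The hypergeometric equation with rational exponents is the classical example, and Katz \cite{Kat} proved that every irreducible rigid Fuchsian system with rational exponents is of geometric origin. If there are accessory parameters, the systems with given local monodromy form a moduli space of positive dimension, and one wants to know how the systems of geometric origin are distributed in it.

The first case is that of rank two with four singularities $0,1,t,\infty$, which contains Heun's equation
\begin{equation}
y''+\left(\frac{\gamma}{z}+\frac{\delta}{z-1}+\frac{\epsilon}{z-t}\right)y'+\frac{\alpha\beta z-q}{z(z-1)(z-t)}y=0,
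\quad \gamma+\delta+\epsilon=\alpha+\beta+1 .
\label{eq:Heun}
\end{equation}
For the exponents attached to Picard's solution of the sixth Painlev\'e equation, Takemura \cite{Tak} used the middle convolution to represent the solutions by integrals on an elliptic curve. In the basic case he expressed the monodromy through two multipliers $(e[1],e[3])\in(\Cplx^*)^2$. The moduli space is a quotient of this torus. Lam and Litt \cite{LaL} showed that its points of geometric origin correspond to torsion points, so that they are Zariski dense. Further infinite families are obtained in a similar way from direct images of rank one local systems (see \cite{KLM}), and they too are parametrized by tori.

Esnault and Kerz \cite{EK} and Budur and Wang \cite{BW} conjectured that Zariski density holds much more generally, in character varieties and in their naturally defined subvarieties. Landesman and Litt \cite{LL} disproved this for very general curves of genus $g$ in rank $1<n<2\sqrt{g+1}$. Lam \cite{Lam} disproved it in rank two for curves of genus two, and for four singularities with unipotent monodromy. Integrality alone is no obstruction, since integral points are potentially dense \cite{Ope}. These results leave open which moduli spaces do have a dense set of points of geometric origin.

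In this paper we prove that density forces a torus. Let $Y$ be an irreducible component of the character variety of a smooth projective variety, or of a curve with local monodromy of finite order. More generally, $Y$ may be any irreducible absolute subvariety in the sense of section \ref{sec:char}. Set $m=\dim Y$. Then one of the following holds (Theorem \ref{thm:main}):
\begin{itemize}
\item the points of geometric origin in $Y$ lie in a closed subvariety of codimension at least two;
\item the normalization of $Y$ is the quotient of $(\Cplx^*)^m$ by a finite group, and the variations of Hodge structure in $Y$ are the images of the points of $(S^1)^m$.
\end{itemize}
By the middle convolution we obtain a corresponding alternative for Fuchsian systems of any rank, with any singularities and any quasi-unipotent local monodromy (Theorem \ref{thm:Fuchs}). For generic semisimple local monodromy this gives a converse of Katz' theorem: density holds only in the rigid case. For moduli spaces of dimension two it gives a finiteness theorem in which no bound on the trace field is assumed.

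The proof uses the energy $E$ of the harmonic metric and its minimum $E_0$ on $Y$. A maximum principle along quaternionic lines shows that $u=\sqrt{2(E-E_0)}$ is plurisubharmonic. We then show that $u$ is a limit of archimedean parts of non-negative height functions. If points of geometric origin are dense, Zhang's inequality \cite{Zh1} forces $u$ to solve the homogeneous Monge-Amp\`ere equation away from its zeros, and this makes Hitchin's metric flat. The idea of a height built from displacements in symmetric spaces and buildings is taken from Breuillard \cite{Bre}. His height vanishes on unitary integral representations. Here the minimum of $E$ need not be unitary, as Takemura's family and the examples in \cite{TT} show, and it is the subtraction of $E_0$ that requires a new argument.

Two questions are not settled here. We do not prove that the points of geometric origin in the second case are the torsion points. Nor do we describe, in the first case, the components of their Zariski closure.

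The sections are arranged in the following way. In section \ref{sec:char} we fix notation and recall non-abelian Hodge theory. In section \ref{sec:max} we prove the maximum principle, and in section \ref{sec:flat} we treat its case of equality. In section \ref{sec:height} we construct the height functions. In section \ref{sec:main} we prove the main theorem. We apply it to Fuchsian systems in section \ref{sec:Fuchs}, and to four singularities and Heun's equation in section \ref{sec:Heun}.

\section{Character variety and energy}\label{sec:char}

Let $\bar X$ be a compact Riemann surface, $D$ a finite subset, $X=\bar X\setminus D$, and $\nu$ a positive integer. Let $\Gamma$ be the quotient of $\pi_1(X)$ by the $\nu$-th powers of the loops around the points of $D$. Set
\begin{equation}
M=\mathrm{Hom}(\Gamma,\GL_n)/\!\!/\GL_n ,
\end{equation}
with its reduced structure. This is an affine variety over $\Rat$, whose complex points are the classes of semisimple representations. The conjugacy classes of the local monodromy are locally constant on $M$. Thus, if we enlarge $D$ or replace $\nu$ by a multiple, then $M$ becomes a union of connected components of the new variety. We may therefore assume that there is a finite unramified covering $z:X\to\Cplx\setminus S$ with $S$ finite, and a Galois covering $C\to\bar X$ ramified exactly over $D$, with index $\nu$. Bundles, metrics and forms are understood to be equivariant objects on $C$, and integrals are taken over $X$.

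Two Hermitian norms on $\Cplx^n$ have a common orthogonal basis. Their distance is the Euclidean length of the vector of logarithms of their ratios on this basis. This is the distance of a symmetric space of non-positive curvature. For a semisimple representation $\rho$ with flat bundle $(V,\nabla)$ we set
\begin{equation}
E(\rho)=\frac12\inf_h\int_X|dh|^2 ,
\end{equation}
where $h$ runs over the Lipschitz metrics on $V$. The infimum is attained by a harmonic metric \cite{Cor}. For this metric we write $\nabla$ as the sum of a unitary connection and a Hermitian form $\Psi=\Phi+\Phi^*$, with $\Phi$ of type $(1,0)$. Then $2E=\|\Psi\|^2$. The group $\Cplx^*$ acts on $M(\Cplx)$ by scaling the Higgs field $\Phi$.

\begin{prop}\label{prop:NAH} $($\cite{Hit,Fuj,Kon,Si1,Si3}$)$
(i) The function $E$ is continuous and proper, and the action of $\Cplx^*$ is continuous. Its fixed points, which are also those of $S^1$, are the representations underlying polarized complex variations of Hodge structure. They form a compact set. If $\rho_j\to\rho$, then a subsequence of the harmonic bundles of $\rho_j$ converges smoothly to that of $\rho$ after unitary gauge transformations.\\
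(ii) The irreducible representations form a smooth open subset of $M$. The $L^2$ metric on harmonic $\mathrm{End}(V)$-valued one-forms is a real analytic hyperk\"ahler metric on it, with complex structures $I,J,K$. Here $J$ is the complex structure of $M$, and the holomorphic symplectic form for $J$ is algebraic. The circle acts by isometries which preserve $I$ and rotate $J$ and $K$, with generator $\xi=I\grad E$. The vector $\grad E$ is the harmonic part of $\Psi$, and $E$ is a K\"ahler potential for $J$. More precisely, the Hessian $H$ of $E$ satisfies
\begin{equation}
HI=IH,\qquad HJ=J(1-H).
\label{eq:H}
\end{equation}
\end{prop}

We need this structure on singular subvarieties as well.

\begin{lem}\label{lem:strata}
Let $Y\subset M$ be a closed subvariety which is stable under $\Cplx^*$. Then $Y$ is a finite disjoint union of connected, smooth, locally closed, $\Cplx^*$-stable subvarieties, each of which has the structure described in Proposition \ref{prop:NAH} (ii). The function $|\xi|$, computed on these strata, is upper semicontinuous on $Y$, and $|\xi|^2\leq2E$.
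\end{lem}
\begin{proof}
We first stratify $M$ by the ranks and multiplicities in the decomposition $V=\bigoplus V_i^{\oplus m_i}$. Each stratum is a free finite quotient of an open subset of a product of spaces of irreducible representations. We give it the sum of their metrics with weights $m_i$. Next we intersect $Y$ with each stratum and take successive smooth loci. A complex analytic set is smooth wherever it is a real analytic submanifold, so these loci are stable under $\Cplx^*$. Their tangent spaces are stable under $J$, hence under its rotations by the circle, hence under $K$ and $I$. They contain $\xi$ and $\grad E$, and so the whole structure restricts to them.

On every stratum, $|\xi|$ is the $L^2$ distance from $\Psi$ to the space spanned by the smooth exact and coexact $\mathrm{End}(V)$-valued forms. For reducible $V$ this follows by decomposing into blocks. It gives $|\xi|\leq\|\Psi\|$. It also exhibits $|\xi|$ as an infimum of continuous functions of the harmonic bundle, and Proposition \ref{prop:NAH} (i) gives the semicontinuity.
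\end{proof}

It follows that the irreducible components of $Y$ are stable under $\Cplx^*$. We call a closed subvariety of $M$ {\it absolute} if it is defined over $\bar\Rat$ and all its Galois conjugates are stable under $\Cplx^*$. This is a weak form of a notion due to Simpson \cite{Si2}. The irreducible components of $M$ are absolute. If $B$ is a smooth projective variety and $\bar X\subset B$ is a general linear curve section, then $\pi_1(\bar X)\to\pi_1(B)$ is surjective, and the character variety of $B$ is a closed subvariety of $M$. By \cite{Si1}, its irreducible components are absolute, and so are those of the loci $\dim H^i(B,V)\geq r$.

From now on $Y$ is irreducible, stable under $\Cplx^*$, and of dimension $m>0$. We denote its open stratum by $Y^\circ$. All strata have even dimension, so $m$ is even and $Y\setminus Y^\circ$ has codimension at least two. Set
\begin{equation}
E_0=\min_YE,\qquad u=\sqrt{2(E-E_0)},\qquad Q=u^2-|\xi|^2 .
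\end{equation}
The proof of the next lemma uses the filtrations which define Simpson's stratification \cite{Si4}.

\begin{lem}\label{lem:fixed}
The fixed points of $\Cplx^*$ in $Y^\circ$ at which $u>0$ form a countable union of real analytic submanifolds of real dimension at most $m-2$.
\end{lem}
\begin{proof}
Let $F$ be a connected component of the zero set of the Killing field $\xi$ on $Y^\circ$. It is a totally geodesic submanifold with tangent space $\ker H$, and $E$ has a constant value $e$ on it. By Eq.(\ref{eq:H}), $F$ is complex for $I$ and totally real for $J$. Hence its real dimension is even and at most $m$. We assume that it equals $m$, and prove that $e=E_0$.

Let $V=V^0\supset V^1\supset\dots\supset V^n=0$ be holomorphic subbundles of a flat bundle, with $\nabla V^p\subset V^{p-1}\otimes\Omega^1$. We split this filtration orthogonally by the harmonic metric. Let $a_p$ be the component of $\nabla$ from the $p$-th summand to the $(p-1)$-st, which has type $(1,0)$. Let $b_p$ be the $(0,1)$-part of the component in the opposite direction. The Chern-Weil formula for the projection of $\nabla$ to $V^p$ gives $\langle a_p,b_p^*\rangle=c\deg V^p$, with a fixed constant $c>0$. The corresponding component of $\Phi$ is $(a_p+b_p^*)/2$. Therefore
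\begin{equation}
E=\|\Phi\|^2\geq\frac14\sum_p\|a_p+b_p^*\|^2\geq c\sum_p\deg V^p .
\label{eq:CW}
\end{equation}
Equality holds for the Hodge filtration of a variation of Hodge structure.

Let $W\subset Y^\circ$ be the set of points which admit such a filtration with $c\sum\deg V^p\geq e$. Locally on $Y^\circ$ the flat bundles form a holomorphic family, and the degrees of their subsheaves are bounded above. We may allow the $V^p$ to be subsheaves, since saturation does not decrease the degree. The properness of relative Quot spaces then shows that $W$ is a closed analytic subset. It contains $F$, which is totally real of maximal dimension, so $W=Y^\circ$. By Eq.(\ref{eq:CW}) and continuity we have $E\geq e$ on $Y$.
\end{proof}

\section{Maximum principle for the energy}\label{sec:max}

We improve the inequality $|\xi|^2\leq2E$ by the constant $2E_0$. On each stratum the Killing field $\xi$ has covariant derivative $IH$, and therefore
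\begin{equation}
\tfrac12\Hess|\xi|^2(w,w)=|Hw|^2-R(w,\xi,\xi,w),
\label{eq:Killing}
\end{equation}
where $R$ is the curvature tensor. At a point where $\xi\neq0$ we set $a=\grad E/|\xi|$, and we define a degenerate elliptic operator by
\begin{equation}
\square f=\sum_{w=a,\,Ia,\,Ja,\,Ka}\Hess f(w,w).
\end{equation}
On a hyperk\"ahler manifold, $R$ is unchanged when $I$, $J$ or $K$ is applied to its first two or to its last two arguments. The Bianchi identity for $R(\xi,I\xi,J\xi,K\xi)$ therefore gives Berger's identity
\[
R(I\xi,\xi,\xi,I\xi)+R(J\xi,\xi,\xi,J\xi)+R(K\xi,\xi,\xi,K\xi)=0 .
\]
Thus the curvature does not contribute to $\square|\xi|^2$. From Eqs.(\ref{eq:H}, \ref{eq:Killing}) we obtain
\begin{align}
&\square E=2,\qquad \grad Q=2|\xi|(1-H)a, \label{eq:box}\\
&\square Q=4-4|Ha|^2-4|(1-H)a|^2=8\langle(1-H)a,Ha\rangle . \nonumber
\end{align}

\begin{prop}\label{prop:psh}
We have $Q\geq0$ on $Y$. The function $u$ is plurisubharmonic on $Y^\circ$ with respect to $J$, and it is smooth and strictly plurisubharmonic where $Q>0$.
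\end{prop}
\begin{proof}
Let $\varepsilon>0$. By Lemma \ref{lem:strata}, the function $Q+2\varepsilon E$ is lower semicontinuous and bounded below by the proper function $2\varepsilon E-2E_0$. It therefore has a minimum at a point of some stratum. Suppose that $\xi\neq0$ at this point. The vanishing of the gradient gives $(1-H)a=-\varepsilon a$, and Eq.(\ref{eq:box}) gives
\[
\square(Q+2\varepsilon E)=-8\varepsilon(1+\varepsilon)+4\varepsilon<0 .
\]
This is impossible at a minimum. Hence $\xi=0$ there, and the minimum value is non-negative. Letting $\varepsilon\to0$ we obtain $Q\geq0$.

Where $u>0$, Eq.(\ref{eq:H}) gives
\[
\Hess u(w,w)+\Hess u(Jw,Jw)=\frac{|w|^2}{u}-\frac{dE(w)^2+dE(Jw)^2}{u^3}\geq\frac{Q}{u^3}|w|^2 .
\]
Where $u=0$, the mean value inequality holds because $u\geq0$.
\end{proof}

\section{Flat metric and torus parametrization}\label{sec:flat}

We say that $Y$ has a {\it torus parametrization} if there are a finite group $G$ of automorphisms of the variety $T=(\Cplx^*)^m$ and a finite surjective morphism $p:T\to Y$ with the following properties:
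\begin{itemize}
\item $p$ identifies $T/G$ with the normalization of $Y$;
\item $G$ acts freely on $p^{-1}(Y^\circ)$;
\item $p(e)$ underlies a polarized complex variation of Hodge structure if and only if $e\in(S^1)^m$.
\end{itemize}
The trace of each element of $\Gamma$ is then a Laurent polynomial in $e$.

\begin{prop}\label{prop:flat}
Assume that $Q$ vanishes on a non-empty locally closed complex hypersurface $Z$ of $Y^\circ$, and that $u$ has a zero in $Y^\circ$. Then $Y$ has a torus parametrization.
\end{prop}
\begin{proof}
{\it Step 1: $Q$ vanishes on $Y^\circ$.} We may assume that $Z$ is smooth. If $\xi$ were everywhere tangent to $Z$, then the tangent spaces of $Z$ would be stable under $K$, as in Lemma \ref{lem:strata}. This is impossible, because $\dim Z$ is odd. We shrink $Z$ so that $\xi$ is nowhere tangent to it, and choose holomorphic coordinates with $Z=\{z_m=0\}$.

Suppose that the real analytic function $Q\geq0$ is not identically zero. Then $Q=P+O(|z_m|^{j+1})$ for some $j\geq2$, where $P\geq0$ is a non-zero homogeneous polynomial of degree $j$ in $z_m,\bar z_m$, whose coefficients depend on the other coordinates. By Eq.(\ref{eq:box}),
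\[
\square Q=4|\xi|^{-1}\langle\grad Q,Ha\rangle .
\]
The operator $\square$ is the trace of the Levi form on a complex plane which is not tangent to $Z$. The terms of order $j-2$ therefore give $\partial^2P/\partial z_m\partial\bar z_m=0$. A non-negative harmonic function of $z_m$ which vanishes at the origin is zero, and we have a contradiction.

{\it Step 2: $Y^\circ$ is flat.} Since $Q=0$, we have $H\grad E=\grad E$, and Eq.(\ref{eq:Killing}) becomes
\[
R(w,\xi,\xi,w)=|Hw|^2-\langle Hw,w\rangle .
\]
Let $F=\{u=0\}\cap Y^\circ$, which is the zero set of $\xi$. Along $F$ we obtain $H^2=H$. Thus $H$ is the projection onto the normal space, and $J$ exchanges the tangent and normal spaces. Away from $F$ we take $w=a$ and obtain $R(a,Ia,Ia,a)=0$. When we approach $F$ along a unit normal vector $w$, the vector $a$ tends to $w$. Hence $R(w,Iw,Iw,w)=0$ for all normal vectors. Applying $J$, we obtain the same equality for all tangent vectors. The totally geodesic K\"ahler submanifold $(F,I)$ thus has zero holomorphic sectional curvature, and so it is flat.

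We extend Euclidean coordinates $x$ on a piece of $F$ to holomorphic coordinates $x+\sqrt{-1}y$ for $J$. The function $f=u^2$ satisfies $f=|y|^2+O(|y|^3)$, and the equation $Q=0$ reads
\[
\sum_{i,k}f^{i\bar k}f_if_{\bar k}=2f ,
\]
where $(f^{i\bar k})$ is the inverse of the complex Hessian. We now use the uniqueness argument for Grauert tubes \cite{GS}. Suppose that $f=|y|^2+P+O(|y|^{j+1})$, with $P$ homogeneous of degree $j\geq3$ in $y$. The terms of degree $j$ give $(2j-j(j-1))P=2P$, that is, $(j-1)(j-2)P=0$. Hence $u^2=|y|^2$. The metric is therefore Euclidean in these coordinates, and it is flat on $Y^\circ$ by analyticity.

{\it Step 3: uniformization.} Let $Y'$ be the normalization of $Y$. The top power $\Omega$ of the symplectic form trivializes the canonical sheaf of $Y'$, since $Y'\setminus Y^\circ$ has codimension at least two. On $Y^\circ$ the form $\Omega\wedge\bar\Omega$ is a constant multiple of $(dd^cE)^m$. On a resolution of $Y'$ the function $E$ is continuous and plurisubharmonic, so this measure is locally finite and $\Omega$ has no poles. Thus $Y'$ has canonical singularities.

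The flat metric extends over any smooth point of $Y'$. Indeed, a ball minus an analytic set of codimension at least two is simply connected. A parallel holomorphic unitary coframe on it extends by Hartogs' theorem, and its determinant cannot acquire a zero. Greb, Kebekus and Peternell \cite[Theorem 1.14, Corollary 1.16]{GKP} proved that a quasi-projective variety with log terminal singularities, whose smooth locus has flat tangent bundle, has a smooth finite covering which is \'etale in codimension one. Let $\tilde Y\to Y'$ be such a covering. It is \'etale over $Y^\circ$, and the flat metric extends to $\tilde Y$ as before. The metric is complete, because $u$ is proper and $1$-Lipschitz.

The universal covering of $\tilde Y$ is therefore $\Cplx^m$, and $u=|y|$ on it by analytic continuation. The inverse image of $Y^\circ$ in $\Cplx^m$ is simply connected. Hence $\Lambda=\pi_1(Y^\circ)$ acts on $\Cplx^m$ by holomorphic isometries which preserve $|y|$. It contains $\pi_1(\tilde Y)$ with finite index, so it acts discretely and cocompactly on $\Rea^m$. By Bieberbach's theorem its translations form a lattice $\Lambda_0\subset\Rea^m$ of finite index. Set $T=\Cplx^m/\Lambda_0\simeq(\Cplx^*)^m$ and $G=\Lambda/\Lambda_0$.

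The induced holomorphic map $p:T\to Y$ is proper. By Eq.(\ref{eq:growth}) below, whose proof is independent of this section, the traces have polynomial growth on $T$. They are therefore Laurent polynomials, and $p$ is a finite morphism. The morphism $T/G\to Y$ is finite and birational, so it is the normalization. Finally, $Q$ is non-negative and lower semicontinuous, so it vanishes on all of $Y$. The fixed points of the circle are thus the zeros of $u$, whose inverse image is $\Rea^m/\Lambda_0$.
\end{proof}

\section{Height functions attached to the energy}\label{sec:height}

We first replace the energy by a finite sum. For a finite oriented graph $\Delta\subset X$ we set
\begin{equation}
E_\Delta(\rho)=\frac12\inf\sum_{e}d_e^2 .
\end{equation}
The infimum is taken over the choices of Hermitian norms on the fibers of $V$ at the vertices. The number $d_e$ is the distance between the norms at the two ends of the edge $e$, compared by parallel transport.

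\begin{lem}\label{lem:graph}
For every $\eta>0$ there is a connected graph $\Delta$ such that $\pi_1(\Delta)\to\Gamma$ is surjective and $E_\Delta\leq E\leq(1+\eta)E_\Delta$ on $M(\Cplx)$.
\end{lem}
\begin{proof}
Let $\Omega_r=\{|z|\leq1/r,\ \mathrm{dist}(z,S)\geq r\}$ with $r$ small. We take a square grid whose mesh $\varepsilon$ is much smaller than $r$. Let $\Delta$ be the inverse image in $X$ of the boundaries of the squares which meet $\Omega_r$.

Let $h$ be the harmonic metric. We translate $\Delta$ by $\tau\in[0,\varepsilon]^2$ and evaluate $h$ at the vertices. Then $d_e^2$ is at most $\varepsilon$ times the integral of the squared derivative of $h$ along the translated edge. Averaging over $\tau$ gives $E_\Delta\leq E$.

Conversely, let norms be given at the vertices. On each square we interpolate geodesically along the two horizontal sides, and then along the vertical segments. Since the distance between two geodesics is convex, the integral of $|dh|^2$ over the square is at most half the sum of $d_e^2$ over its four sides. The integral over all the squares is thus at most $\Sigma=\sum_ed_e^2$.

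Around each point of $C$ over $D$, the metric $h$ is now defined on an annulus whose modulus is at least a constant times $\log(1/r)$. On some concentric circle we therefore have $\int|\partial_\vartheta h|^2d\vartheta=O(\Sigma/\log(1/r))$. The circumcenter of the image of this circle is fixed by the local monodromy, and its distance from the image is at most the length of the image. We replace $h$ inside the circle by the geodesic cone from the circumcenter. By convexity, the cone has energy $O(\Sigma/\log(1/r))$. The constants do not depend on $\rho$, and the lemma follows for small $r$.
\end{proof}

In particular, for each $\gamma\in\Gamma$ there is a constant $c_\gamma$ such that
\begin{equation}
|\tr\rho(\gamma)|\leq n\exp\bigl(c_\gamma\sqrt{E(\rho)}\bigr).
\label{eq:growth}
\end{equation}

We next prove a lemma on Hermitian bundles over a number field $k$. Such a bundle is a $k$-vector space with a lattice and with Hermitian norms at the infinite places, so it has a norm at every place $v$. Sums over places are taken with the weights $[k_v:\Rat_v]/[k:\Rat]$. For a non-zero linear map $A$ we set $h(A)=\sum_v\log\|A\|_v$, with operator norms.

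The Harder-Narasimhan filtration $V^{\geq s}$, indexed by slopes, defines one more norm, for the trivial absolute value of $k$. Namely $\|x\|_0=e^{-s}$, where $s$ is the largest number with $x\in V^{\geq s}$. We extend this norm to exterior and tensor products by means of bases adapted to the filtration. The following facts are standard (see \cite[Appendix A]{Bos}):
\begin{itemize}
\item a map $V\to W$ of norm at most one at all places satisfies $\|\cdot\|_0\leq1$;
\item an isomorphism $\iota:\det V\to\det W$ satisfies $\log\|\iota\|_0=h(\iota)$;
\item multiplying the norms by $e^{c_v}$ multiplies $\|\cdot\|_0$ by $e^{\sum_vc_v}$.
\end{itemize}

\begin{lem}\label{lem:HN}
Let $V$ and $W$ be Hermitian bundles of rank $n$, and let $g(t)$ be an isomorphism from $V$ to $W$ over $k((t))$. Let $A:\wedge^rV\to\wedge^rW$ be the leading coefficient of $\wedge^rg(t)$. Then $\log\|A\|_0\leq h(A)$, with equality if $r=n$.
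\end{lem}
\begin{proof}
By the theory of elementary divisors, there are bases $e_i$ of $V$ and $f_i$ of $W$, and a partition of $\{1,\dots,n\}$ into consecutive intervals $I_+,I_0,I_-$, with the following property. We have $Ae_I=f_I$ if $I_+\subset I\subset I_+\cup I_0$, and $Ae_I=0$ otherwise. Here $e_I$ and $f_I$ denote exterior products, and $s=r-|I_+|$ satisfies $1\leq s\leq|I_0|$.

Let $P$ be a vector space with basis $p_1,\dots,p_n$. Define $\alpha:V\to P$ by $\alpha e_i=p_i$ for $i\notin I_-$ and $\alpha e_i=0$ for $i\in I_-$. Define $\beta:W\to P$ by $\beta f_i=p_i$ for $i\notin I_+$ and $\beta f_i=0$ for $i\in I_+$. Let $\iota:\det P\to\det W$ match the two bases. Then
\begin{equation}
Ax\wedge y=\iota(\alpha x\wedge\beta y)\qquad(x\in\wedge^rV,\ y\in\wedge^{n-r}W).
\label{eq:iota}
\end{equation}

We make $P$ a Hermitian bundle. At each place, $P_0=\alpha(V)\cap\beta(W)$ has two norms, induced by the quotient norms of $\alpha(V)$ and $\beta(W)$. Let $\sigma_1\geq\sigma_2\geq\cdots$ be the ratios of the second norm to the first on a common orthogonal basis. We rescale the norms of $W$ at finitely many places so that $\sigma_s=1$ everywhere. This changes the two sides of the assertion by the same amount. We give $P_0$ the norm for which the same basis is orthogonal and each of its vectors has the smaller of its two lengths. We then let $P$ be the orthogonal sum of $P_0$, an orthogonal complement of $P_0$ in $\alpha(V)$, and an orthogonal complement of $P_0$ in $\beta(W)$. At almost all places this is the standard norm.

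By construction, $\alpha$ and $\beta$ have norm at most one at all places. Moreover
\[
\|\iota\|_v=\frac{\|f_{I_+}\|_v}{\|e_{I_+}\|_v}\prod_i\max(1,\sigma_i)
=\frac{\|f_{I_+}\|_v}{\|e_{I_+}\|_v}\,\sigma_1\cdots\sigma_s=\|A\|_v ,
\]
where $e_{I_+}$ is measured in the quotient of $V$ by the remaining basis vectors. The three facts above and Eq.(\ref{eq:iota}) now give $\log\|A\|_0\leq\log\|\iota\|_0=h(\iota)=h(A)$. The case $r=n$ is the second of these facts.
\end{proof}

The following construction uses the heights on quotients introduced by Burnol \cite{Bur} and Zhang \cite{Zh2}. What we need is that the lower bound in (iii) is exactly zero, since the graph becomes arbitrarily large.

\begin{prop}\label{prop:height}
Let $0<\eta<1$. There are a projective scheme $\mathcal P$ over $\Zint$, an ample line bundle $\mathcal L$ on it with a continuous semipositive metric, a section $s$ of $\mathcal L$, a number $\ell>0$, and a closed embedding of $M$ in $\{s\neq0\}\subset\mathcal P_\Rat$, such that:\\
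(i) the function $\phi=-\ell^{-1}\log\|s\|$ satisfies $(1-\eta)\sqrt{2E}\leq\phi\leq\sqrt{2E}$ on $M(\Cplx)$;\\
(ii) at a representation with values in $\GL_n(\bar\Zint)$ we have $\|s\|_v=1$ for all finite places $v$;\\
(iii) every algebraic point of the closure of $M$ has non-negative height.
\end{prop}
\begin{proof}
Take $\Delta$ as in Lemma \ref{lem:graph}. The group $\mathcal G=\prod_{\rm vertices}\GL_n$ acts on $\mathcal R=\prod_{\rm edges}\GL_n$ by changes of bases, and parallel transport embeds $M$ in $\mathcal R/\!\!/\mathcal G$. Let $N$ be large. For each family $\lambda=(\lambda_e)$ of integer vectors $\lambda_{e,1}\geq\dots\geq\lambda_{e,n}$ with $\sum_e|\lambda_e|^2\leq N^2$, we set
\[
w_\lambda(g)=\bigotimes_e\bigotimes_{r=1}^n(\wedge^rg_e)^{\otimes(\lambda_{e,r}-\lambda_{e,r+1})},\qquad\lambda_{e,n+1}=0 .
\]
Only the determinants can occur with negative exponents. The collection $w(g)=(w_\lambda(g))$ lies in a representation $\mathcal W$ of $\mathcal G$ over $\Zint$. The component for $\lambda=0$ is $w_0=1$, and $w$ is a closed embedding of $\mathcal R$ in the affine space $\{w_0=1\}$.

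At each place we give $\mathcal W$ the maximum of the operator norms of the components. If $\mu_e$ is the vector of logarithms of the singular values of $g_e$, in decreasing order, then
\begin{equation}
\log\|w(g)\|=\max_\lambda\sum_e\langle\lambda_e,\mu_e\rangle=(N-O(1))\Bigl(\sum_e|\mu_e|^2\Bigr)^{1/2} .
\label{eq:norm}
\end{equation}
The term $O(1)$ is non-negative, and it is bounded in terms of $\Delta$ and $n$.

Let $\mathcal P=\mathrm{Proj}\,\Zint[\mathcal W]^{\mathcal G}$, which is projective by \cite{Ses}. Take $\mathcal L=\mathcal O(b)$ with $b$ sufficiently divisible, $s=w_0^b$, and $\ell=bN$. Let $m_v(w)$ be the infimum of $\|\cdot\|_v$ on the orbit of $w$ over an algebraic closure of the local field. We give an invariant form $f$ of degree $b$ the norm $|f(w)|_v/m_v(w)^b$. At finite places this is the norm defined by the model $(\mathcal P,\mathcal L)$, by Burnol's theorem (\cite{Bur}, see also \cite{Zh2,Mac}).

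At the infinite place let $\mathcal B$ be the closed unit ball of $\mathcal W$. We claim that
\begin{equation}
m_\infty(w)=\sup_f\Bigl(|f(w)|\big/\sup_{\mathcal B}|f|\Bigr)^{1/\deg f},
\label{eq:sup}
\end{equation}
where $f$ runs over the invariant forms of positive degree. The right side is clearly at most the left side. Suppose that $m_\infty(w)>1$. The closure of the orbit is an algebraic set disjoint from the compact convex set $\mathcal B$. By Cartan's theorem B and the Oka-Weil theorem, there is a polynomial $f$ which equals $1$ on the orbit and satisfies $\sup_{\mathcal B}|f|<1$. Averaging over the unitary groups makes $f$ invariant. By Cauchy's estimate, some homogeneous part of a high power of $f$ is larger in absolute value at $w$ than on $\mathcal B$. This proves Eq.(\ref{eq:sup}). Thus $m_\infty$ is both an infimum and a supremum of continuous functions, and the metric is continuous and semipositive.

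Property (i) follows from Eq.(\ref{eq:norm}) and Lemma \ref{lem:graph} when $N$ is large. Property (ii) holds because $w_0=1$ and the matrices $g_e$ can be chosen in $\GL_n(\bar\Zint)$.

We prove (iii). An algebraic point of the closure of $M$ is represented by a semistable vector $w$ which is the leading coefficient of $w(g(t))$, for some number field $k$ and some $g(t)\in\mathcal R(k((t)))$. Its height is $b\sum_v\log m_v(w)$, and $m_v(w)=\|w\|_v$ for almost all $v$. Since we may enlarge $k$, it is enough to show that $\sum_v\log\|\gamma_vw\|_v\geq0$ for every family $\gamma_v\in\mathcal G(k_v)$ with almost all $\gamma_v=1$. Such a family defines a Hermitian bundle at each vertex.

Each non-zero component $w_\lambda$ is a tensor product of leading coefficients of the maps $\wedge^rg_e(t)$ and $\det g_e(t)^{-1}$. Operator norms are multiplicative, so Lemma \ref{lem:HN} gives $\log\|w_\lambda\|_0\leq h(w_\lambda)$. Suppose that $\|w_\lambda\|_0<1$ for all $\lambda$. We split the Harder-Narasimhan filtrations and approximate the slopes by rational numbers. This gives a one-parameter subgroup of $\mathcal G$ which contracts $w$ to zero, contrary to semistability. Hence for some $\lambda$ we have
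\[
\sum_v\log\|\gamma_vw\|_v\geq h(w_\lambda)\geq\log\|w_\lambda\|_0\geq0 .\qedhere
\]
\end{proof}

\section{Distribution of local systems of geometric origin}\label{sec:main}

We call a point of $M$ {\it special} if it is represented by a semisimple representation into $\GL_n(\bar\Zint)$ all of whose Galois conjugates underlie polarized complex variations of Hodge structure. Direct summands of polarized integral variations of Hodge structure are special \cite{Del}. So are local systems of geometric origin, because a polarized variation extends across a divisor around which its monodromy is trivial. The defining property is preserved by restriction from a projective variety to a curve.

Let $Z\subset M$ be an irreducible subvariety of dimension $d\geq1$ in which special points are Zariski dense. It is defined over a number field $k$. We regard its model over $k$ as an integral affine scheme over $\Rat$, whose complex points form the disjoint union of the conjugates $Z^\sigma$. As coordinates we use finitely many traces and an integral generator of $k$.

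We choose special points $x_j\in Z$ which eventually leave every proper closed subvariety. Let $\mu_j$ be the uniform probability measure on the Galois orbit of $x_j$. By Proposition \ref{prop:NAH} (i), we may assume that $\mu_j$ converges to a probability measure $\mu$, which is supported on the compact set of fixed points of $\Cplx^*$. The following lemma is a variant of Fekete's argument with an auxiliary polynomial.

\begin{lem}\label{lem:thin}
The measure $\mu$ gives no mass to a real analytic submanifold of real dimension less than $d$, or to a complex subvariety of dimension less than $d$.
\end{lem}
\begin{proof}
Such a set is covered by countably many sets $\Sigma$ of the following kind: $\Sigma$ is the image of the polydisc of radius $1/2$ in $\Cplx^{d-1}$ under a map $g$ which is holomorphic near the closed unit polydisc.

There are at least $cN^d$ monomials of degree at most $N$ which are linearly independent over $\Rat$ on $Z$, with $c>0$. Their combinations $P$ with integer coefficients in $[0,e^N]$ number at least $e^{cN^{d+1}}$. The Taylor coefficients of $P\circ g$ are $e^{O(N)}$. Fix $B>0$. There are $O_B(N^{d-1})$ coefficients of order at most $BN$, and $e^{O_B(N^d)}$ possibilities for their values up to an error $e^{-BN}$. For large $N$, two of our polynomials give the same possibility. Their difference $P$ is non-zero on $Z$. It satisfies $|P|\leq e^{c'N}$ on the support of $\mu$ and $|P|\leq e^{c'N}2^{-BN}$ on $\Sigma$, where $c'$ does not depend on $B$.

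For large $j$ the number $P(x_j)$ is a non-zero algebraic integer, so $\int\log|P|\,d\mu_j\geq0$. By upper semicontinuity,
\[
0\leq\int\log|P|\,d\mu\leq N\bigl(c'-B\mu(\Sigma)\log2\bigr).
\]
Since $B$ is arbitrary, $\mu(\Sigma)=0$.
\end{proof}

We use Zhang's inequalities \cite[Theorem 5.2]{Z h1} in the following form. Let $\bar L$ be a semiample line bundle with a continuous semipositive metric on an integral projective arithmetic variety, whose generic fiber is smooth of dimension $d$, and assume that $L^d>0$. Then
\begin{equation}
\liminf_jh_{\bar L}(x_j)\geq\frac{\bar L^{d+1}}{(d+1)L^d}
\label{eq:Zhang}
\end{equation}
for every sequence which eventually leaves every proper closed subvariety. Moreover, if all algebraic points have non-negative height, then so do all effective cycles. The reduction to ample bundles with smooth metrics is made by adding a small positive bundle and regularizing.

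\begin{thm}\label{thm:main}
Let $Y\subset M$ be an irreducible absolute subvariety of dimension $m>0$, for instance an irreducible component of $M$ or of the character variety of a smooth projective variety. Then either the special points of $Y$ lie in a closed subvariety of codimension at least two, or $Y$ has a torus parametrization.
\end{thm}
\begin{proof}
Suppose that the Zariski closure of the special points has an irreducible component $Z$ of dimension $d\geq m-1$. Since $m$ is even, $d\geq1$. We choose $k$ so that $Y$ is also defined over $k$, and take $x_j$ and $\mu$ as above. On each $Z^\sigma$ we use the functions $u$ and $Q$ of $Y^\sigma$. They are compatible with complex conjugation. By Lemmas \ref{lem:fixed} and \ref{lem:thin}, the measure $\mu$ is concentrated on the zeros of $u$ in the open strata of the $Y^\sigma$. It gives the same mass to each $Z^\sigma$, so $u$ has a zero in $Y^\circ$.

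Set $\varrho=\sqrt{2E}$, and let $c$ be the largest of the values $2E_0$ for the $Y^\sigma$. For large $R$ we set $\eta=R^{-2}$ and $\delta=(c+3)/R$, and we take $\phi$ from Proposition \ref{prop:height}. We compare it with
\[
\psi_0=(1-2\eta)u+\delta .
\]
Where $\varrho=R$ we have $u\geq R-c/R$, and hence $\psi_0>R\geq\phi$. Where $\varrho>\delta/\eta$ we have $\psi_0<(1-\eta)\varrho\leq\phi$. Define
\begin{equation}
\psi=\psi_0\ \text{ on }\{\varrho\leq R\},\qquad\psi=\max(\psi_0,\phi)\ \text{ on }\{\varrho\geq R\}.
\end{equation}
This function is continuous and non-negative, and it equals $\phi$ outside a compact set. By Proposition \ref{prop:psh} it is plurisubharmonic on a dense Zariski open set. Being continuous, it is plurisubharmonic on a resolution of $Z$.

Choose an integral projective model, birational to $Z$, which has smooth generic fiber and maps to $\mathcal P$. Let $\bar L$ be the pull-back of $\mathcal L$, with the metric changed so that $-\log\|s\|=\ell\psi$. This metric is continuous and semipositive. The heights of the points where $s=0$ are unchanged, and they are non-negative by Proposition \ref{prop:height} (iii). At the other points all the local terms $-\log\|s\|_v$ are non-negative. The effective cycle $\mathrm{div}(s)$ therefore has non-negative height, and the induction formula for intersection numbers gives
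\begin{equation}
\bar L^{d+1}\geq\ell^{d+1}\int\psi\,(dd^c\psi)^d\geq\ell^{d+1}(1-2\eta)^{d+1}\int_{\varrho<R}u\,(dd^cu)^d .
\label{eq:lower}
\end{equation}

The number $L^d/\ell^d$ is bounded by a constant $c''$ independent of $R$. Indeed, let $\phi_*,L_*,\ell_*$ be the data for $\eta=1/2$. Then $\phi\leq2\phi_*$, so on a common model of the generic fibers the divisor $2L_*/\ell_*-L/\ell$ is effective. Both terms are nef, and hence $(L/\ell)^d\leq(2L_*/\ell_*)^d$.

By Proposition \ref{prop:height} (ii), $h_{\bar L}(x_j)=\ell\int\psi\,d\mu_j$, which tends to $\ell\delta$. Eqs.(\ref{eq:Zhang}, \ref{eq:lower}) give
\[
(1-2\eta)^{d+1}\int_{\varrho<R}u\,(dd^cu)^d\leq(d+1)c''\delta .
\]
Letting $R\to\infty$, we obtain $u\,(dd^cu)^d=0$ on $Z$. At a point where $Q>0$, the function $u$ is positive and strictly plurisubharmonic. Hence $Q=0$ on $Z\cap Y^\circ$. This set contains a hypersurface of $Y^\circ$, and Proposition \ref{prop:flat} applies.
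\end{proof}

\section{Fuchsian systems with given local monodromy}\label{sec:Fuchs}

Let $\bar X$ be the Riemann sphere. At each point of $D$ we fix a conjugacy class in $\GL_n(\Cplx)$ whose eigenvalues are roots of unity. Arbitrary Jordan blocks are now allowed. Let $\mathcal M$ be the moduli space of irreducible local systems on $X$ with this local monodromy. It is a smooth variety, which we assume to be non-empty. The classes are called rigid if $\dim\mathcal M=0$.

\begin{thm}\label{thm:Fuchs}
Let $\mathcal M_0$ be a connected component of $\mathcal M$ of dimension $m>0$. Assume that its points of geometric origin do not lie in a closed subvariety of codimension at least two. Then $\mathcal M_0\simeq U/G$, where $U\subset(\Cplx^*)^m$ is an open set whose complement has codimension at least two, and $G$ is a finite group of automorphisms of $(\Cplx^*)^m$ acting freely on $U$. The trace of each monodromy matrix is a Laurent polynomial on $U$.
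\end{thm}
\begin{proof}
If the local monodromy has finite order, then $\mathcal M_0=Y^\circ$ for an irreducible component $Y$ of $M$. Theorem \ref{thm:main} applies, and we take $U=p^{-1}(Y^\circ)$.

We reduce the general case to this one by the middle convolution. We choose the coordinate so that $\infty\notin D$, and regard $\infty$ as an additional singularity. Suppose that there is a Jordan block of size greater than one. We tensor with a rank one local system of finite order, so that this block has eigenvalue $1$ and the scalar monodromy at $\infty$ is not $1$. Let $\chi\neq1$ be a root of unity such that $\chi^{\pm1}$ is not an eigenvalue at any singularity.

By \cite[Chapters 2, 6, 8]{Kat}, the operation $MC_\chi$ preserves irreducibility and geometric origin, and it has the inverse $MC_{\chi^{-1}}$. For both operations the new local monodromy is determined by the old one. For our choice of $\chi$, the blocks with eigenvalue $1$ at the finite singularities are shortened by one, the other blocks keep their sizes, and all new blocks have size one. The eigenvalues remain roots of unity. The matrix formulae of Dettweiler and Reiter \cite{DR} show that $MC_\chi$ is an isomorphism of the two moduli spaces as algebraic varieties. After finitely many such steps the local monodromy has finite order.

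The traces of the original local systems are regular functions on $U$, and they extend to the torus.
\end{proof}

Semisimple classes are called {\it generic} if, for $0<r<n$, it is impossible to choose $r$ eigenvalues from each class so that the product of all chosen eigenvalues is $1$. In this case we obtain a converse of Katz' theorem.

\begin{cor}\label{cor:generic}
Assume that the classes are semisimple and generic. Then the local systems of geometric origin are Zariski dense in $\mathcal M$ if and only if the classes are rigid. Otherwise they lie in a closed subvariety of codimension at least two. In particular, they are finite in number if $\dim\mathcal M=2$.
\end{cor}
\begin{proof}
The rigid case is Katz' theorem. By genericity every representation with the given local monodromy is irreducible, so each component satisfies $Y=Y^\circ$. If $Y$ has positive dimension and a torus parametrization, then it is a free quotient of a torus, and its Euler characteristic is zero.

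On the other hand, Mellit \cite{Mel} proved the formula of Hausel, Letellier and Rodriguez-Villegas for the Poincar\'e polynomial of $\mathcal M$. In genus zero this formula involves only the square of the variable, so the odd Betti numbers vanish. The Euler characteristic of $Y$ is therefore positive, and the first alternative of Theorem \ref{thm:main} holds.
\end{proof}

\section{Four singularities and Heun's equation}\label{sec:Heun}

Fix $t\in\Cplx\setminus\{0,1\}$ and rational numbers $\theta_0,\theta_1,\theta_t,\theta_\infty$. We consider $\mathrm{SL}_2$-local systems on the complement of $\{0,1,t,\infty\}$ whose monodromy around $i$ has trace $2\cos\pi\theta_i$. As in \cite{Tak}, the parameters of Picard's solution and of its Okamoto transforms fall into two families:
\begin{align}
&\theta_0,\theta_1,\theta_t,\theta_\infty\in\Zint+1/2; \label{eq:O1}\\
&\theta_0,\theta_1,\theta_t,\theta_\infty\in\Zint,\qquad\theta_0+\theta_1+\theta_t+\theta_\infty\in2\Zint+1 . \label{eq:O2}
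\end{align}

We recall the description of the character variety $\mathcal S$ from \cite{Iwa,CL}. It is the complement of a triangle of lines in a projective cubic surface, which is smooth along the triangle and has only rational double points. The smooth points of $\mathcal S$ are the irreducible local systems none of whose four local monodromy matrices is scalar. There are four singular points if and only if Eq.(\ref{eq:O1}) or Eq.(\ref{eq:O2}) holds, and $\mathcal S$ is then the Cayley cubic.

\begin{cor}\label{cor:four}
Infinitely many points of $\mathcal S$ are of geometric origin if and only if Eq.(\ref{eq:O1}) or Eq.(\ref{eq:O2}) holds.
\end{cor}
\begin{proof}
Under Eq.(\ref{eq:O1}) there are infinitely many representations with finite binary dihedral image. Under Eq.(\ref{eq:O2}) their middle convolutions give infinitely many local systems of geometric origin \cite{LaL}.

Conversely, suppose that there are infinitely many. By Theorem \ref{thm:Fuchs}, the smooth locus of $\mathcal S$ is $U/G$. Since $\mathcal S$ is normal and affine, $\mathcal S=(\Cplx^*)^2/G$. For a singular point $x$, let $r_x$ be the number of exceptional curves over $x$ in the minimal resolution, and let $g_x$ be the order of the local fundamental group. The resolved projective cubic has Euler characteristic $9$ and Picard number $7$. Hence the smooth locus of $\mathcal S$ has Euler characteristic $6-\sum(r_x+1)$, and $\sum r_x\leq4$. The vanishing of the Euler characteristic of the torus gives
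\[
\sum_x\Bigl(r_x+1-\frac1{g_x}\Bigr)=6 .
\]
With at most two singular points the left side is less than $6$. With three singular points the type is $3A_1$ or $2A_1+A_2$, and the left side is $9/2$ or $17/3$. Thus there are four singular points.
\end{proof}

For Heun's equation (Eq.(\ref{eq:Heun})), after a twist which makes the determinant trivial, we have $(\theta_0,\theta_1,\theta_t,\theta_\infty)=(1-\gamma,1-\delta,1-\epsilon,\alpha-\beta)$. Then Eq.(\ref{eq:O1}) is the finite-gap case $\gamma,\delta,\epsilon,\alpha-\beta\in\Zint+1/2$, and Eq.(\ref{eq:O2}) is the case $\gamma,\delta,\epsilon,\alpha+1/2,\beta+1/2\in\Zint$ treated in \cite{Tak}. For all other rational exponents and for each $t$, only finitely many monodromy representations of geometric origin occur as $q$ varies.

\end{document}
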